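# Dirichlet eigenvalues with a perimeter constraint: full regularity for almost every index, and convergence to the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimizers of the $k$-th Dirichlet eigenvalue among subsets of $\mathbb R^d$ of given perimeter are known to be analytic outside a singular set of dimension at most $d-8$. We prove that, in every dimension, the singular set is empty for a set of indices $k$ of density one. For these indices every minimizer is bounded by an analytic sphere that is $C^1$-close to the round one. We also prove, with no exceptional indices, that the minimizers have uniformly bounded diameter and converge to the ball in the Hausdorff distance. This answers a question of De Philippis and Velichkov.

## 1. Introduction

Let $d\ge2$ and consider
$$\min\{\lambda_k(\Omega):\ \Omega\subset\mathbb R^d\text{ open},\ P(\Omega)=1,\ |\Omega|<\infty\}.\tag{$P_k$}$$
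As usual, a minimizer is identified with the set of its points of Lebesgue density one.

**Known results.**

- De Philippis and Velichkov [DV] proved that minimizers exist, are bounded and connected, and have $C^{1,\alpha}$ boundary outside a closed set $\operatorname{Sing}\Omega$ of dimension at most $d-8$. Their diameter bound depends on $k$. Related functionals are treated in [DLPV].
- Bogosel [Bo] proved that $\partial\Omega\setminus\operatorname{Sing}\Omega$ is real-analytic. To my knowledge this is the best regularity result for $(P_k)$. It leaves the singular set unchanged.
- Minimizers converge to the ball as $k\to\infty$ when $d=2$, where they are convex (Bucur and Freitas [BF]). The same holds in any dimension if convexity is imposed as a constraint (van den Berg [vdB]). See [Fa, FL] for recent work in convex classes. For $(P_k)$ with $d\ge3$, convergence is stated as open in [DV, Remark 1.4].

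**New results.** Let $B$ be the ball of perimeter one centred at the origin, and $\omega_n$ the volume of the unit ball of $\mathbb R^n$. Call a set *$\eta$-spherical* if it is a translate of
$$\{t\theta:\ \theta\in\partial B,\ 0\le t<1+\varphi(\theta)\}\qquad\text{with}\quad\|\varphi\|_{C^1(\partial B)}\le\eta .$$

**Theorem 1.** *Let $d\ge2$ and $\varepsilon,\eta\in(0,1)$.*

**(a)** *For all but at most $C(d,\varepsilon,\eta)K^{1-1/d+\varepsilon}$ of the indices $k\le K$, every minimizer of $(P_k)$ has empty singular set, has real-analytic boundary, and is $\eta$-spherical.*

**(b)** *For every $k$, the singular set of every minimizer is covered by $C(d,\varepsilon)k^{\varepsilon}$ balls of radius $k^{-1/d}$.*

**(c)** *For every $k$, every minimizer has diameter at most $C(d)$. For every $k\ge k_0(d)$, every minimizer satisfies, after a translation and with $C=C(d)$,*
$$\big(1-Ck^{-1/(4d^2)}\big)B\subset\Omega\subset\big(1+Ck^{-1/(4d^2)}\big)B,$$
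$$\lambda_k(\Omega)=4\pi^2\Big(\frac{k}{\omega_d|B|}\Big)^{2/d}\big(1+O(k^{-1/d}\log k)\big).$$

We do not prove that the exceptional set in (a) is finite. For the sum of eigenvalues, one of the functionals of [DV, Theorem 1.2], it is finite.

**Theorem 2.** *For $k\ge k_0(d,\eta)$, every minimizer of $\lambda_1+\dots+\lambda_k$ under the same constraint has empty singular set and is $\eta$-spherical.*

**Method.** We rescale so that $\lambda_k=1$. A modification in a ball of radius $r$ then loses at most about $r^d$ eigenvalues, up to logarithms. We bound the perimeter needed to restore them. This gives almost-minimality of the perimeter above the wavelength, uniformly in $k$. Below the wavelength, the mean curvature is controlled by eigenfunctions that could concentrate. We exclude concentration by a Carleman estimate derived from the Euler–Lagrange equation.

## 2. Preliminaries

Constants $C,c>0$ depend only on $d$ unless indicated. "Large $k$" means that $k$ exceeds a threshold depending on $d$ and on the fixed parameters, never on the minimizer. We write $B_r=B_r(0)$ and use standard facts on sets of finite perimeter from [M].

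For $|E|<\infty$ let $\widetilde H^1_0(E)=\{u\in H^1(\mathbb R^d):u=0\text{ a.e. outside }E\}$. Let $N(E,\lambda)$ be the largest dimension of a subspace of $\widetilde H_0^1(E)$ on which $\int|\nabla u|^2\le\lambda\int u^2$, and put $N(E)=N(E,1)$. The function $N$ is monotone in $E$, superadditive on disjoint sets, and additive on sets at positive distance. Also $N(E,t^2)=N(tE)$.

For real $t$ put
$$p(t)=\inf\{P(E):\ |E|<\infty,\ N(E)\ge t\}.$$
Thus $p$ is nondecreasing and vanishes for $t\le0$. Testing with cubes gives $p(k)\le Ck^{(d-1)/d}$.

A minimizer of $(P_k)$, dilated so that $\lambda_k=1$, is called *$k$-optimal*. Let $\Omega$ be $k$-optimal, $\mu$ its perimeter measure, and $d_\Omega=\operatorname{dist}(\cdot,\Omega^c)$. We use the following facts from [DV, Sections 4–5].

- **(F1)** $\Omega$ is open, bounded and connected, $H^1_0(\Omega)=\widetilde H^1_0(\Omega)$, and $P(\Omega)=p(k)$.
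- **(F2)** $P(\Omega)\le P(F)$ whenever $F\supset\Omega$ and $|F|<\infty$. Consequently $\mu(B_r(x))\le Cr^{d-1}$ for all $x,r$, and
$$|B_r(x)\setminus\Omega|\ge cr^d\qquad(x\notin\Omega,\ r>0).\tag{1}$$
- **(F3)** $d_\Omega$ is superharmonic in $\Omega$. This is [DV, Lemma 5.3], stated there in the equivalent viscosity form.
- **(F4)** $\Omega$ is an almost-minimizer of perimeter, with constants depending on $\Omega$. In particular $\mu=\mathcal H^{d-1}|_{\partial\Omega}$, and $\mu(B_r(x))\ge cr^{d-1}$ for $x\in\partial\Omega$ and $r\le r(\Omega)$.

For $X\in C^1_c(\mathbb R^d;\mathbb R^d)$ put $\Omega_t=(I+tX)(\Omega)$ and $P'(X)=\frac{d}{dt}P(\Omega_t)|_{t=0}$. We say that *$|H|\le A$ in an open set $G$* if $|P'(X)|\le A\int|X|\,d\mu$ for all $X$ supported in $G$. We use three classical theorems.

- **Monotonicity** [S, §17]. If $x\in\partial\Omega$ and $|H|\le A$ in $B_r(x)$, then $\mu(B_r(x))\ge ce^{-Ar}r^{d-1}$.
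- **Allard's theorem** [S, §24]. There are dimensional constants $\varepsilon_0,\gamma>0$ as follows. Suppose $x\in\partial\Omega$, $|H|\le\varepsilon_0/r$ in $B_r(x)$, and $\mu(B_r(x))\le(1+\varepsilon_0)\omega_{d-1}r^{d-1}$. Then in $B_{\gamma r}(x)$, after a rotation, $\Omega$ is the subgraph of a function $\phi$ with $|\nabla\phi|\le1$ and $[\nabla\phi]_{C^{1/2}}\le Cr^{-1/2}$.
- **Tamanini's theorem** [T]. Fix $A>0$ and $\beta\in(0,1)$. Suppose $P(E_i)\le P(F)+Ar^{d-1+\beta}$ whenever $F\triangle E_i$ lies in a ball of radius $r\le1$. Suppose $0\in\partial E_i$ and $E_i\to\{z\cdot e<0\}$ in $L^1_{\rm loc}$, where $|e|=1$. Then $0$ is eventually a regular point of $\partial E_i$, and the outer normals satisfy $\nu_{E_i}(0)\to e$.

We fix the notation
$$w=\frac{\omega_d}{(2\pi)^d},\qquad w|B_R|=k,\qquad h=R^{1-1/(4d)},$$
$$n=\lceil3\log_2k\rceil+2,\qquad \ell=2n+1,\qquad\Lambda=1+k^{-3}.$$
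Thus $R=R_k\simeq k^{1/d}$ and $\ell\simeq\log k$. By scaling, for large $k$ and $t\le k$,
$$N(F,\Lambda)\ge t\quad\Longrightarrow\quad P(F)\ge\Lambda^{-(d-1)/2}p(t)\ge p(t)-1/k.\tag{2}$$

By Poincaré's inequality we can fix $s=s(d)<1/\sqrt d$ such that
$$\int_Qv^2\le\frac14\int_Q|\nabla v|^2\tag{3}$$
whenever $Q$ is a cube of side $s$ and $v\in H^1(Q)$ either has mean zero or vanishes on at least half of $Q$.

## 3. The perimeter cost of an eigenvalue

The first lemma is Courant's bracketing argument, with the remainder expressed through the perimeter.

**Lemma 3.** *If $E$ is bounded, open and satisfies (1), then*
$$N(E)\le w|E|+CP(E)\log(2+|E|).$$
*Moreover $N(B_r)\ge w|B_r|-Cr^{d-1}\log r$ for $r\ge2$.*

*Proof.* Consider open dyadic cubes of sides $2^is$, $i\ge0$. Let $\mathcal Q$ consist of the maximal ones contained in $E$, together with the cubes of side $s$ that are not contained in $E$ but satisfy $|Q\cap E|>|Q|/2$.

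A cube of side $t\ge s$ has $wt^d+O(t^{d-1})$ eigenvalues at most $1$, for either Dirichlet or Neumann conditions. By (3), the cubes of side $s$ not covered by $\mathcal Q$ contribute nothing in Neumann bracketing. Writing $t_Q$ for the side of $Q$, we get
$$N(E)\le w|E|+C\sum_{Q\in\mathcal Q}t_Q^{d-1}.$$

For $Q\in\mathcal Q$ there is a point of $E^c$ within distance $2\sqrt d\,t_Q$ of its centre. By (1), the concentric ball of radius $3\sqrt d\,t_Q$ contains volume at least $ct_Q^d$ of both $E$ and $E^c$. By the relative isoperimetric inequality it carries perimeter at least $ct_Q^{d-1}$. For each fixed side length these balls have bounded overlap, and at most $C\log(2+|E|)$ side lengths occur. This proves the upper bound.

For $B_r$, use Dirichlet bracketing on the maximal cubes. They cover all but $Cr^{d-1}$ of its volume. ∎

**Lemma 4.** *For large $k$ we have $p(k)=P(B_R)(1+O(\ell/R))$. After a translation, every $k$-optimal set satisfies*
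$$|\Omega\triangle B_R|\le h^{d-1/4},\qquad B_{R-h}\subset\Omega .$$

*Proof.* Lemma 3 gives $p(k)\le P(B_{R+C\ell})$, and then $|\Omega|\ge|B_R|-C\ell R^{d-1}$. The isoperimetric inequality now shows that $P(\Omega)/P(B_R)$ and $|\Omega|/|B_R|$ are both $1+O(\ell/R)$.

The quantitative isoperimetric inequality [FMP] bounds the relative $L^1$ distance to a ball by $C$ times the square root of the relative perimeter deficit. So after a translation
$$|\Omega\triangle B_R|\le C\ell^{1/2}R^{d-1/2}\le R^{d-1/2+1/(16d)}=h^{d-1/4}.$$
A point of $B_{R-h}\setminus\Omega$ would give $|B_R\setminus\Omega|\ge ch^d$ by (1), which is impossible. ∎

From now on, $k$-optimal sets are translated in this way. For a set $D$ write $D_t=\{\operatorname{dist}(\cdot,D)<t\}$.

**Lemma 5 (cutting).** *If $E$ is $j$-optimal for some $j$ and $D$ is measurable, then*
$$N(E\setminus D,\Lambda)\ge j-C\ell\,|E\cap D_\ell|.$$

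*Proof.* Let $\mathcal V$ be the span of the eigenfunctions of $E$ with eigenvalue at most $1$. The Dirichlet Laplacian $\Delta$ maps $\mathcal V$ into itself with $L^2$ norm at most $1$. For $v\in\mathcal V$ and bounded Lipschitz $\chi$ we have the localization formula
$$\int|\nabla(\chi v)|^2=-\int\chi^2v\,\Delta v+\int|\nabla\chi|^2v^2.\tag{4}$$

Fix a grid of side $s$. Let $\mathcal W$ consist of those $u\in\mathcal V$ for which $\int_Q\Delta^iu=0$ for all $0\le i<n$ and all grid cubes $Q\subset D_\ell$ with $|Q\cap E|>|Q|/2$. Then $\dim\mathcal W\ge j-C\ell|E\cap D_\ell|$.

Let $u\in\mathcal W$ with $\|u\|_2=1$, and put $a(i,t)=\int_{D_t}(\Delta^iu)^2\le1$. Let $i<n$ and $t\le2n-1$. Every grid cube meeting $D_t$ lies in $D_{t+1}$, and (3) applies to $\Delta^iu$ on it. Using (4) with $\chi=(1-\operatorname{dist}(\cdot,D_{t+1}))_+$, we obtain
$$a(i,t)\le\frac14\int_{D_{t+1}}|\nabla\Delta^iu|^2\le\frac12\max\{a(i,t+2),\,a(i+1,t+2)\}.$$
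Iterating $n$ times gives $\int_{D_1}u^2\le2^{-n}$.

Now take $\chi=\min\{\operatorname{dist}(\cdot,D),1\}$. Then $\chi u\in\widetilde H^1_0(E\setminus D)$ and $\int(\chi u)^2\ge1-2^{-n}$. By (4), $\int|\nabla(\chi u)|^2\le1+2^{-n}$. So multiplication by $\chi$ is injective on $\mathcal W$, and the Rayleigh quotient on its image is at most $1+2^{2-n}\le\Lambda$. ∎

Define
$$J(m)=J_k(m)=p(k)-p(k-m)\qquad(m\ge0).$$
Lemma 5 and (2) show that, for large $k$ and $k$-optimal $\Omega$,
$$P(\Omega)-P(F)\le J\big(C\ell|\Omega\cap D_\ell|\big)+1/k\qquad\text{if }F\supset\Omega\setminus D,\ |F|<\infty.\tag{5}$$

**Lemma 6.** *For large $k$ and all $m>0$,*
$$J(m)\le Cm^{(d-1)/d}\qquad\text{and}\qquad J(m)\le C\Big(\frac mR+\ell^{3d}m^{\frac{d-2}{d-1}}\Big).$$

*Proof.* Since $J(m)=J(\lfloor m\rfloor)$, we may assume that $m$ is a positive integer. Placing two optimal sets far apart gives $p(k)\le p(k-m)+p(m)$, which proves the first bound.

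The second bound follows from $p(k)\le CR^{d-1}$ when $m>2^{-d-1}k$. Otherwise, let $E$ be $(k-m)$-optimal. By Lemma 4 it contains a ball of radius $R/2$. Put
$$r=\min\{m^{1/(d-1)}+\ell^3,\ R/2\},$$
and let $B'$ be any ball of radius $r$. Lemma 5, applied with the unit neighbourhood of $\partial B'$ as $D$, gives
$$k-m\le N(E\cap B',\Lambda)+N(E\setminus B',\Lambda)+C\ell^2r^{d-1}.$$

The set $E\cap B'$ satisfies (1) and has perimeter at most $Cr^{d-1}$. Lemma 3 and scaling give $N(E\cap B',\Lambda)\le w|E\cap B'|+C\ell r^{d-1}$. Using also the lower bound in Lemma 3,
$$N(E\cup B',\Lambda)\ge N(E\setminus B',\Lambda)+N(B')\ge k-m+w|B'\setminus E|-C_1\ell^2r^{d-1}.$$

As the centre of $B'$ moves, $|B'\setminus E|$ takes every value in $[0,|B_r|]$. For large $k$, our choice of $r$ makes both $m$ and $C_1\ell^2r^{d-1}$ at most $w|B_r|/2$. We can therefore arrange that
$$w|B'\setminus E|=m+C_1\ell^2r^{d-1}.$$
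Then (2) gives $p(k)\le P(E\cup B')+1/k$.

The divergence theorem gives $P(G)\ge d|G|/r$ for $G\subset B'$, with equality for $G=B'$. By submodularity of the perimeter,
$$P(E\cup B')-P(E)\le P(B')-P(E\cap B')\le\frac dr|B'\setminus E|.$$
Hence $J(m)\le C(m/r+\ell^2r^{d-2})$. Inserting the value of $r$ proves the claim. ∎

Define the deviation from minimality by
$$\Psi(x,r)=\sup\{P(\Omega)-P(F):\ F\triangle\Omega\subset B_r(x)\}.$$
By (5) and Lemma 6, for large $k$,
$$\Psi(x,r)\le\ell^C\,r^{d-1}\Big(\frac rR+r^{-1/(d-1)}\Big)\qquad(r\ge1).\tag{6}$$

## 4. The Euler–Lagrange equation

For a vector $U=(u_1,\dots,u_q)$ of Dirichlet eigenfunctions of $\Omega$, extended by zero and with eigenvalues $\kappa_i\le1$, set
$$T_U=\sum_i\Big[(|\nabla u_i|^2-\kappa_iu_i^2)I-2\nabla u_i\otimes\nabla u_i\Big].$$
Direct differentiation gives $\operatorname{div}T_U=0$ in $\Omega$.

The next lemma uses the separation argument of [EI, BO, Bo]. We need a form that holds across the singular set.

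**Lemma 7.** *For every $k$ and every $k$-optimal $\Omega$ there is such a vector $U$, with all $\kappa_i=1$, satisfying $\int|U|^2=\frac{d-1}2p(k)$ and*
$$P'(X)=-\int_\Omega T_U:DX\qquad\text{for all }X\in C^1_c(\mathbb R^d;\mathbb R^d).\tag{7}$$

*Proof.* Let $\mathcal V$ be the span of the eigenfunctions with eigenvalue at most $1$, and $\mathcal V_1$ the eigenspace of $1$. Put
$$Q_X(u)=\int\big[(|\nabla u|^2-u^2)\operatorname{div}X-2\nabla u\cdot DX\nabla u\big].$$
Let $M_X$ be the maximum of $Q_X$ on the $L^2$ unit sphere of $\mathcal V_1$.

Take a unit vector $u\in\mathcal V$, let $v$ be its component orthogonal to $\mathcal V_1$, and set $u_t=u\circ(I+tX)^{-1}$. As $t\downarrow0$, with constants depending on $\Omega$ and $X$,
$$\int(|\nabla u_t|^2-u_t^2)\le-c\|v\|_2^2+tM_X+Ct\|v\|_2+O(t^2)\le tM_X+O(t^2).$$
Thus $\lambda_k(\Omega_t)\le1+tM_X+O(t^2)$. Since $\Omega$ minimizes $P\lambda_k^{(d-1)/2}$, we get $P'(X)+bM_X\ge0$, where $b=\frac{d-1}2p(k)$.

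Consider the functionals $X\mapsto P'(X)+bQ_X(u)$, with $u$ a unit vector of $\mathcal V_1$. Their convex hull is compact and finite-dimensional. If it did not contain $0$, separation would give an $X$ on which all of them are negative, a contradiction. So a finite convex combination vanishes. Absorbing $b$ and the weights into the eigenfunctions gives $U$. ∎

**Lemma 8.** *Let $\Omega$ be a bounded open set satisfying (F3) and (F4).*

(i) *Let $0<r\le1$ and $u\in H^1_0(\Omega)$. If $|u|,|\Delta u|\le1$ in $\Omega\cap B_r(x)$, then $|\nabla u|\le C(d,r)$ in $\Omega\cap B_{r/2}(x)$.*

(ii) *If (7) holds and $|U|^2+|\nabla U|^2\le A$ in $\Omega\cap G$, with $G$ open, then $|H|\le CA$ in $G$.*

*Proof.* (i) We localize the barrier of [DV]. Let $a=r/4$ and $z\in\partial\Omega\cap B_{3r/4}(x)$. On $G=\Omega\cap B_a(z)$ put
$$b(y)=a^{-2}|y-z|^2+(da^{-2}+1)\big(2a\,d_\Omega(y)-d_\Omega(y)^2\big).$$
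By (F3), $\Delta b\le-2$ weakly in $G$. Moreover
$$0\le(\pm u-b)_+\le\min\{|u|,\,1-a^{-2}|y-z|^2\},$$
so $(\pm u-b)_+\in H^1_0(G)$. The weak maximum principle gives $|u(y)|\le b(y)\le C(d,r)|y-z|$ in $G$.

Let $y\in\Omega\cap B_{r/2}(x)$. If $d_\Omega(y)<r/8$, take for $z$ a nearest boundary point. Then $|u|\le C(d,r)d_\Omega(y)$ on $B_{d_\Omega(y)}(y)$, and the interior gradient estimate gives the claim. Otherwise apply that estimate on $B_{r/8}(y)$.

(ii) Let $X$ be supported in $G$. Testing $\operatorname{div}T_U=0$ with $\min\{d_\Omega/t,1\}X$ gives
$$|P'(X)|\le CA\limsup_{t\downarrow0}\frac1t\int_{\{0<d_\Omega<t\}}|X|.$$
For small $t$, (F4) gives $\mu(B_{2t}(y))\ge ct^{d-1}$ whenever $0<d_\Omega(y)<t$. By Fubini's theorem, the upper limit is at most
$$C\lim_{t\downarrow0}t^{-d}\int|X(y)|\,\mu(B_{2t}(y))\,dy=C'\int|X|\,d\mu.\qquad∎$$

Through Section 7, $U$ is the vector from Lemma 7. For a unit vector $\xi\in\mathbb R^q$, the function $u=\xi\cdot U$ satisfies $-\Delta|u|\le|u|$ in $\mathbb R^d$. Hence $\sup_{B_{r/2}(x)}|u|\le C(d,r)\|U\|_{L^2(B_r(x))}$. Apply Lemma 8(i) and take the supremum over $\xi$. This bounds $|U|$ and each $|\partial_jU|$ with constants independent of $q$. By Lemma 8(ii),
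$$|H|\le C(d,r)\int_{B_r(x)}|U|^2\quad\text{in }B_{r/4}(x)\qquad(0<r\le1).\tag{8}$$

**Lemma 9.** *Fix $r\in(0,1]$. For large $k$, we have $\mu(B_r(x))\ge\ell^{-2d}$ for all $x\in\partial\Omega$.*

*Proof.* Suppose not. By (1) and the relative isoperimetric inequality, $|\Omega\cap B_r(x)|\le C\ell^{-2d}$.

Divide $[r/2,r]$ into $\ell$ equal intervals, and let $[r',r'']$ be one of them. Let $\chi$ equal $1$ on $B_{r'}(x)$, vanish outside $B_{r''}(x)$, and be radially affine in between. The Faber–Krahn inequality and (4) give
$$\int_{B_{r'}(x)}|U|^2\le C\ell^{-4}\int|\nabla(\chi U)|^2\le C\ell^{-4}\Big(1+\frac{4\ell^2}{r^2}\Big)\int_{B_{r''}(x)}|U|^2\le\frac12\int_{B_{r''}(x)}|U|^2.$$
Hence $\int_{B_{r/2}(x)}|U|^2\le C2^{-\ell}p(k)\le Ck^{-5}$. By (8), $|H|\le1$ in $B_{r/8}(x)$. Monotonicity gives $\mu(B_r(x))\ge cr^{d-1}$, a contradiction. ∎

## 5. Proof of Theorem 1(c)

Let $k$ be large. Put
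$$V(r)=|\Omega\setminus B_r|,\qquad W(r)=\mu(\mathbb R^d\setminus B_r),\qquad A(r)=\mathcal H^{d-1}(\Omega\cap\partial B_r).$$
Given $r\ge R$, choose $t\in(r+h/2,r+h)$ with $A(t)\le2V(r)/h$ and
$$P(\Omega\cap B_t)=P(\Omega)-W(t)+A(t),\qquad P(\Omega\setminus B_t)=W(t)+A(t).$$
This is possible because both identities hold for almost every $t$. Since $\ell<h/2$, inequality (5) with $D=\mathbb R^d\setminus B_t$ gives
$$W(t)\le A(t)+J(C\ell V(r))+1/k.$$

Let $\theta_0=1-1/(d-\frac14)$, so that $\frac{d-2}{d-1}<\theta_0<\frac{d-1}d$. By Lemma 4, $V(r)/R\le V(r)/h\le V(r)^{\theta_0}$. Lemma 6 therefore gives $W(t)+A(t)\le\ell^C(1+V(r))^{\theta_0}$. By the isoperimetric inequality for $\Omega\setminus B_t$,
$$W(r+h)\le\ell^C(1+V(r))^{\theta_0},\qquad1+V(r+h)\le\ell^C(1+V(r))^{\theta},$$
where $\theta=\theta_0d/(d-1)<1$.

Iterating the second inequality gives $1+V(R+ih)\le\ell^{C/(1-\theta)}R^{d\theta^i}$. For a suitable $i=i(d)$ and large $k$, this is at most $R^{1/4}$. With $R'=R+(i+1)h$, the first inequality then gives
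$$W(R')\le R^{1/3}.$$

Suppose $\Omega\not\subset B_{R'+h}$. By connectedness, each sphere $\partial B_t$ with $R'<t<R'+h$ meets $\Omega$. It is not contained in $\Omega$, since otherwise $P(\Omega\cup B_t)=W(t)<P(\Omega)$, contrary to (F2). So each of these spheres meets $\partial\Omega$.

There are then at least $h/3$ disjoint unit balls centred on $\partial\Omega$ and lying outside $B_{R'}$. Lemma 9 gives $W(R')\ge h\ell^{-2d}/3$. This is impossible because $h\ge R^{7/8}$. Hence
$$B_{R-h}\subset\Omega\subset B_{R+Ch}.\tag{9}$$

Now dilate by $p(k)^{-1/(d-1)}$. The resulting minimizer of $(P_k)$ has $\lambda_k=p(k)^{2/(d-1)}$. Since $h/R\simeq k^{-1/(4d^2)}$, both asymptotic statements follow from (9) and Lemma 4.

For each of the finitely many remaining $k$, (8) and monotonicity give $\mu(B_1(x))\ge c(d,k)$ for all $x\in\partial\Omega$. Every hyperplane separating two points of the bounded connected set $\Omega$ meets $\partial\Omega$. Counting disjoint unit balls bounds the diameter in terms of $d$ and $k$. ∎

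## 6. Regularity at the wavelength scale

Fix $\sigma\in(0,1/2)$ and put $\delta=R^{-\sigma}$. Call $x\in\partial\Omega$ *quiet* if
$$\Psi(x,R^\sigma)\le\delta .$$

**Proposition 10.** *For large $k$, if $x$ is quiet, then $|H|\le R^{-\sigma/4}$ in $B_{1/4}(x)$.*

*Proof.* **Step 1: an exterior ball.** For $a\le1$, the translation estimate for $BV$ functions gives
$$\int_{B_1(x)\setminus\Omega}\frac{|\Omega\cap B_a(y)|}{|B_a|}\,dy\le a\,\mu(B_2(x))\le Ca.$$
By (1), there is $y\in B_1(x)$ such that $v(r)=|\Omega\cap B_r(y)|$ satisfies $v(a)\le Ca^{d+1}$.

Compare $\Omega$ with $\Omega\setminus B_r(y)$ and use the isoperimetric inequality. For almost every $r<a$,
$$\mu(B_r(y))\le v'(r)+\delta,\qquad c\,v(r)^{(d-1)/d}\le2v'(r)+\delta .$$
If $c\,v(a/2)^{(d-1)/d}\ge2\delta$, then $(v^{1/d})'\ge c'$ on $(a/2,a)$, so $v(a)\ge c''a^d$. Fix $a=a(d)$ so small that this is impossible. Then $v(a/2)\le C\delta$.

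Choosing $r\in(a/4,a/2)$ with $v'(r)\le C\delta$ gives $\mu(B_{a/4}(y))\le C\delta<\ell^{-2d}$. By Lemma 9 with radius $a/8$, the ball $B_{a/8}(y)$ misses $\partial\Omega$. Since $v(a/8)\le C\delta$, it misses $\Omega$. Put $r_0=a/16$, so that $U=0$ on $B_{2r_0}(y)$.

**Step 2: the first variation is small.** Let $X$ be supported in $B_r(x)$ with $r\le R^\sigma$, and suppose $\|DX\|_\infty\le1$. For $|t|\le1/2$,
$$-\delta\le P(\Omega_t)-P(\Omega)\le tP'(X)+Ct^2r^{d-1}.$$
Take $t=\pm\sqrt\delta/2$. By homogeneity, every $X$ supported in $B_r(x)$ satisfies
$$|P'(X)|\le C(1+r^{d-1})\sqrt\delta\,\|DX\|_\infty.\tag{10}$$

**Step 3: a Carleman estimate.** We combine inner and outer variations, as in Almgren's frequency formula, with a logarithmically convex weight.

Use coordinates $z$ centred at $y$. Write $|z|=r_0e^t$ and denote $\partial_t$ by a dot. Put
$$t_0=\log\frac2{r_0},\qquad L=\frac{64(d+1)t_0}\sigma,\qquad\tau=\frac{\sigma\log R}{16Lt_0}.$$
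Thus $L$ is independent of $k$, while $\tau\to\infty$. Fix a smooth nonincreasing $\zeta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$f(t)=\zeta(t-L)\,e^{\tau(L-t)_+^2/2},\qquad g(t)=\int_t^\infty f^2 .$$
Let $X$ be $g(t)z$, multiplied by a fixed cutoff that vanishes for $|z|\le r_0$ and equals $1$ for $|z|\ge2r_0$. Then $X$ is supported in $\{|z|\le r_0e^{L+1}\}$, and $\|DX\|_\infty\le C_Le^{\tau L^2}$.

In $\Omega$ we have $DX=gI-f^2\,z\otimes z/|z|^2$. Therefore
$$T_U:DX=\big((d-2)g-f^2\big)\big(|\nabla U|^2-|U|^2\big)+2f^2\frac{|\dot U|^2}{|z|^2}-2g|U|^2.\tag{11}$$
Testing $-\Delta U=U$ with $((d-2)g-f^2)U$ shows that the first term on the right has integral
$$\int|z|^{-2}\big((d-2)f^2+2f\dot f\big)\,U\cdot\dot U\,dz .$$

Put $M=|z|^{(d-2)/2}f$, which is a $C^{1,1}$ function of $t\ge0$. Write $dz=|z|^d\,dt\,d\vartheta$ with $\vartheta\in S^{d-1}$. The first two terms on the right of (11) then have integral
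$$\iint\big(2M\dot M\,U\cdot\dot U+2M^2|\dot U|^2\big)\,dt\,d\vartheta=\iint\Big(2|\partial_t(MU)|^2+(M\ddot M-\dot M^2)|U|^2\Big)\,dt\,d\vartheta.$$
Here we integrated by parts once in $t$. There are no boundary terms, because $U=0$ for $t<\log2$ and $M=0$ for $t>L+1$. Since $M\ddot M-\dot M^2=|z|^{d-2}(f\ddot f-\dot f^2)$, equation (7) yields
$$-P'(X)\ge\int\Big[\frac{f\ddot f-\dot f^2}{|z|^2}-2g\Big]|U|^2\,dz.$$

For $0\le t<L$ we have $f\ddot f-\dot f^2=\tau f^2$ and $g\le(L+1)f^2$. So the bracket is at least $f^2$ there once $k$ is large. For $t>L$ the bracket is independent of $\tau$ and at least $-C$. Using (10) and $\int|U|^2\le CR^{d-1}$, we get
$$\int_{\{t<L\}}e^{\tau(L-t)^2}|U|^2\,dz\le C_L\sqrt\delta\,e^{\tau L^2}+CR^{d-1}.$$

On $B_1(x)\subset B_2(y)$ we have $t\le t_0\le L/2$. Hence
$$\int_{B_1(x)}|U|^2\le C_L\sqrt\delta\,e^{2\tau Lt_0}+CR^{d-1}e^{-\tau L^2/4}=C_LR^{-3\sigma/8}+CR^{-2}.$$
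The proposition now follows from (8). ∎

Put $\rho=\sqrt{hR}=R^{1-1/(8d)}$ and $\beta=\sigma/(10d)$. For $x\in\partial\Omega$ let $\Pi_x=\{z:(z-x)\cdot x<0\}$. Since $\rho^2/R=h$, (9) implies, for each fixed $A\ge1$ and large $k$,
$$(\Omega\triangle\Pi_x)\cap B_{A\rho}(x)\subset\{\operatorname{dist}(\cdot,\partial\Pi_x)\le CA^2h\}.\tag{12}$$
Note that $h/\rho\to0$.

**Proposition 11.** *For large $k$, every quiet point $x$ is regular and satisfies*
$$\Psi(x,r)\le Cr^{d-1}(r/\rho)^\beta\qquad(0<r\le2\rho).\tag{13}$$

*Proof.* Let $c_0=\gamma/32$, where $\gamma<1$ is the constant in Allard's theorem. Use quietness for $r\le R^\sigma$ and (6) for $r\ge R^\sigma$. This gives
$$\Psi(x,r)\le R^{-\beta}r^{d-1}\qquad(c_0\le r\le2\rho).\tag{14}$$

Write $\Phi(r)=\mu(B_r(x))$. Replacing $\Omega$ by $\Pi_x$ inside $B_\rho(x)$ and using (12), we get
$$\Phi(\rho)\le\omega_{d-1}\rho^{d-1}+Ch\rho^{d-2}+\Psi(x,\rho)=(\omega_{d-1}+o(1))\rho^{d-1}.$$

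Next, replace $\Omega$ inside $B_r(x)$ by the cone over its trace on $\partial B_r(x)$. By the coarea formula, for almost every $r$,
$$\Phi(r)\le\frac r{d-1}\mathcal H^{d-2}(\partial\Omega\cap\partial B_r(x))+\Psi(x,r)\le\frac r{d-1}\Phi'(r)+\Psi(x,r).$$
Since $\Phi$ is nondecreasing, this integrates to
$$4^{d-1}\Phi(1/4)\le\rho^{1-d}\Phi(\rho)+(d-1)\int_{1/4}^\rho\frac{\Psi(x,r)}{r^d}\,dr\le\omega_{d-1}+o(1),$$
because the integral is at most $R^{-\beta}\log(4\rho)$ by (14). Together with Proposition 10, this allows us to apply Allard's theorem in $B_{1/4}(x)$. So $x$ is regular.

Let $\phi$ be the resulting graph function, in coordinates $(z',z_d)$ centred at $x$. On $\{|z'|<2c_0\}$ define the unit vector field
$$\xi(z',z_d)=\frac{(-\nabla\phi(z'),1)}{\sqrt{1+|\nabla\phi(z')|^2}}.$$
It is continuous and equals the outer normal on the graph. Testing the bound on $H$ with vertical vector fields gives $|\operatorname{div}\xi|\le2R^{-\sigma/4}$ in the sense of distributions.

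If $F\triangle\Omega\subset B_r(x)$ with $r\le c_0$, the divergence theorem, applied to mollifications of $\xi$, gives
$$P(\Omega)-P(F)\le2R^{-\sigma/4}|F\triangle\Omega|\le CR^{-\sigma/4}r^d.$$
Combining this with (14), we obtain $\Psi(x,r)\le CR^{-\beta}r^{d-1}\min\{r,1\}$ for $0<r\le2\rho$. This implies (13). ∎

## 7. Proof of Theorem 1(a) and (b)

**Part (a).** Put $m_k=\lceil R_k^{2d\sigma}\rceil$. Call $k$ *good* if $J_k(m_k)\le R_k^{-\sigma}/2$. By monotonicity of $p$ and telescoping,
$$\sum_{k\le K}J_k(m_k)\le\sum_{k\le K}\big(p(k)-p(k-m_K)\big)\le m_K\,p(K).$$
So the number of $k\le K$ that are not good is at most
$$2R_K^\sigma m_K\,p(K)\le CK^{1-1/d+3\sigma}.$$

Let $k$ be good and large, and let $\Omega$ be $k$-optimal. By (5),
$$\Psi(x,R^\sigma)\le J(C\ell R^{d\sigma})+1/k\le R^{-\sigma}$$
for every $x\in\partial\Omega$. Thus every boundary point is quiet. By Proposition 11, $\operatorname{Sing}\Omega=\emptyset$. By [Bo], $\partial\Omega$ is real-analytic.

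Now take any good $k_i\to\infty$, any $k_i$-optimal sets $\Omega_i$, and any $x_i\in\partial\Omega_i$. Pass to a subsequence with $x_i/|x_i|\to e$. By (12), the sets $(\Omega_i-x_i)/\rho_i$ converge locally to $\{z\cdot e<0\}$.

By (13), these sets satisfy the hypothesis of Tamanini's theorem. Indeed, a ball that meets the boundary lies in a ball of twice the radius centred on the boundary, and for other balls the hypothesis is trivial. Hence $\nu_{\Omega_i}(x_i)\to e$. This proves that
$$\sup_{x\in\partial\Omega}\Big|\nu_\Omega(x)-\frac x{|x|}\Big|\to0$$
as $k\to\infty$ through good indices, uniformly over $k$-optimal sets.

For large good $k$, a ray from the origin can therefore cross $\partial\Omega$ only transversally and outwards, so it crosses exactly once. Thus $\partial\Omega$ is an analytic radial graph. After rescaling to perimeter one, (9) gives $\|\varphi\|_\infty\to0$, and the convergence of the normals gives $\|\nabla\varphi\|_\infty\to0$. Taking $\sigma=\varepsilon/3$ proves (a).

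**Part (b).** Let $k$ be any large index. Choose a maximal family $x_1,\dots,x_j$ of non-quiet boundary points at mutual distances at least $3R^\sigma$. In each ball $B_{R^\sigma}(x_i)$ some modification saves more than $R^{-\sigma}$ of perimeter. Perform all these modifications at once. By (5) and the first bound of Lemma 6,
$$jR^{-\sigma}\le C(\ell jR^{d\sigma})^{(d-1)/d}+1/k.$$
Hence $j\le C\ell^{d-1}R^{d^2\sigma}$.

By Proposition 11 and maximality, the balls $B_{3R^\sigma}(x_i)$ cover $\operatorname{Sing}\Omega$. Each is covered by $CR^{d\sigma}$ unit balls, so $Ck^{(d+2)\sigma}$ unit balls suffice. Rescale and take $\sigma=\varepsilon/(d+2)$. For the finitely many remaining $k$, use the diameter bound in (c). ∎

## 8. Proof of Theorem 2

Write $S=\lambda_1+\dots+\lambda_k$, and let $\Omega_k$ minimize $S$ at perimeter one. By [DV] it is bounded, open, and satisfies (F3) and (F4). The Li–Yau inequality [LY] states that
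$$S(\Omega_k)\ge\frac{4\pi^2d}{d+2}\,k^{1+2/d}(\omega_d|\Omega_k|)^{-2/d}.$$
By Weyl's law this is asymptotically an equality for $B$. Since $S(\Omega_k)\le S(B)$ and $|\Omega_k|\le|B|$, we get $|\Omega_k|\to|B|$. By [FMP], after translations $\Omega_k\to B$ in $L^1$. All perimeters equal one, so the perimeter measures converge weakly, without loss of mass.

Put $\lambda=\lambda_k(\Omega_k)$. Yang's inequality [A],
$$\lambda_k\le\Big(1+\frac4d\Big)\frac1{k-1}\sum_{j<k}\lambda_j,$$
gives $\lambda\le CS(\Omega_k)/k\le Ck^{2/d}$. Let $\Omega=\sqrt\lambda\,\Omega_k$, and let $U_0=(u_1,\dots,u_k)$ be its first $k$ orthonormal eigenfunctions.

The sum of the Rayleigh–Ritz values on the span of the functions $u_j\circ(I+tX)^{-1}$ bounds $S(\Omega_t)$ from above. So, for both signs of $t$,
$$S(\Omega_t)\le S(\Omega)+t\int T_{U_0}:DX+O(t^2).$$
Since $\Omega$ minimizes $PS^{(d-1)/2}$, equation (7) holds for $U=\sqrt b\,U_0$, where
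$$b=\frac{(d-1)P(\Omega)}{2S(\Omega)}\le\frac{C\lambda^{(d-1)/2}}k .$$

The Dirichlet heat semigroup satisfies $\|e^{\Delta}\|_{L^2\to L^\infty}\le C$. All the eigenvalues involved are at most $1$, so $u=\xi\cdot U_0$ satisfies $|u|+|\Delta u|\le C$ for every unit vector $\xi$. Lemma 8 gives $|H|\le Cb$ for $\Omega$. Scaling back, $\Omega_k$ satisfies
$$|H|\le C\lambda^{d/2}/k\le C.$$

Monotonicity and the convergence of the perimeter measures now give $\partial\Omega_k\to\partial B$ in the Hausdorff distance. For a small fixed radius and all large $k$, Allard's theorem therefore applies at every point of $\partial\Omega_k$. The singular set is empty, and the uniform $C^{1,1/2}$ bounds give uniform convergence of the normals. As in Section 7, $\Omega_k$ is $\eta$-spherical for large $k$. ∎
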